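\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\renewcommand\t{\mathfrak t}
\newcommand\FF{\mathfrak F}
\newcommand\cO{\mathcal O}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cY{\mathcal Y}
\newcommand\VW{\mathsf{VW}}
\newcommand\vir{\mathrm{vir}}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\vd{vd}
\DeclareMathOperator\hgt{ht}
\DeclareMathOperator\Fl{Fl}
\DeclareMathOperator\Ob{Ob}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Bun{Bun}
\DeclareMathOperator\Sym{Sym}
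\DeclareMathOperator\Spec{Spec}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}

\title[Vafa-Witten invariants for semisimple groups]{Vafa-Witten invariants for projective surfaces: semisimple gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
We define Vafa-Witten invariants of a projective surface for every semisimple gauge group and every topological type, allowing strictly semistable objects. They come from virtual localisation on a moduli space of Higgs bundles on bubble trees, which has a symmetric obstruction theory and a proper Hitchin map. They are deformation invariant.

When $p_g>0$ they depend on no choices, not even the polarisation. For $PGL_r$, with rank and degree coprime, they recover the invariants of Tanaka and Thomas up to an explicit eta product. On canonically polarised surfaces we compute the first term of the partition function for every adjoint group.
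\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a smooth connected complex projective surface with polarisation $H$, and let $G$ be a connected complex semisimple group. Vafa and Witten \cite{VW} attach a partition function to $S$ and the compact form of $G$. Their S-duality conjecture concerns every such group, but on a general surface the partition function has a mathematical definition only in type A. This paper removes that restriction.

\subsection{Higgs bundles}
A \emph{Higgs bundle} is a principal $G$-bundle $E$ on $S$ together with a section
$$
\phi\ \in\ H^0(\ad E\otimes K_S).
$$
Its \emph{type} $\gamma$ consists of a class in $H^2(S,\pi_1G)$ and the characteristic numbers given by $H^4(BG,\Q)$. If $d_i$ are the degrees of the basic invariant polynomials of $G$, the Hitchin map $h$ sends $(E,\phi)$ to a point of
$$
B\ =\ \bigoplus_iH^0\big(K_S^{d_i}\big).
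$$
It is equivariant for the $\C^*$ action scaling $\phi$.

\subsection{The $SU(r)$ invariant and later work}
For $SU(r)$ one can compactify using torsion-free sheaves. Assuming that semistability implies stability, Tanaka and Thomas \cite[Theorem 6.1]{TT1} construct a symmetric obstruction theory on the moduli space of trace-free Higgs sheaves of rank $r$, determinant $L$ and $c_2=n$. Localisation then gives deformation invariants, which we denote by $\VW^{\mathrm{TT}}_{r,L,n}$. The semistable case is treated in \cite{TT2, Li} and a K-theoretic refinement in \cite{Th}. Formulae in higher rank are conjectured in \cite{GKL}, and the monopole part of the rank 2 formula of Vafa and Witten is proved in \cite{AKL}.

Much less is known for other groups. Bu \cite{Bu} defines motivic invariants of Vafa-Witten type for orthogonal and symplectic groups. Closest to this paper, Lee and Yoo \cite{LY} construct a symmetric obstruction theory on the stack of stable Higgs bundles for any semisimple $G$, as a first step towards invariants. Two obstacles remain. Instantons bubble, so the $\C^*$-fixed locus of that stack need not be compact. And outside type A no coprimality condition excludes strictly semistable objects.

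\subsection{An invariant for every group}
We deal with the first obstacle by letting $S$ sprout trees of projective planes, on which $E$ remains a principal bundle. Such bubble trees come from gauge theory. Holomorphic versions were studied by Buchdahl \cite{Buc} and Chen \cite{Ch}, and a compactification in rank 2 was announced by Markushevich, Tikhomirov and Trautmann \cite{MTT}. Section \ref{bubble} proves what we need about them. We deal with the second obstacle as Mochizuki \cite{Mo} does, by adding flags with generic weights. We call this extra choice an \emph{auxiliary stability}.

For \emph{every} $(S,H,G,\gamma)$ the result is a Deligne-Mumford stack $X$, proper over $B$, with a symmetric perfect obstruction theory (Theorems \ref{proper} and \ref{main}). If $\Fl$ is the variety of added flags, we set
\begin{equation}\label{def}
\VW_{G,\gamma}(S)\ :=\ \frac{(-1)^{\dim\Fl}}{e(\Fl)}\int_{[X^{\C^*}]^{\vir}}\frac1{e(N^{\vir})}\ \in\ \Q.
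\end{equation}
This is deformation invariant. When all automorphism groups are finite the flags can be omitted.

\subsection{Wall crossing}
Tanaka and Thomas ask whether their invariants are independent of the polarisation \cite[Section 1.6]{TT1}. Theorem \ref{indep} shows that
\begin{center}
\emph{if $p_g(S)>0$ then $\VW_{G,\gamma}(S)$ depends only on $S$, $G$ and $\gamma$.}
\end{center}
So neither $H$ nor the auxiliary stability matters. Both may lie on either side of any wall, and $H$ may lie on one.

\subsection{Comparison with $SU(r)$}
Suppose that $\gcd(r,\deg L)=1$. Let $\gamma_n$ be the type of the $PGL_r$-bundle underlying a vector bundle of determinant $L$ and $c_2=n$. Theorem \ref{compare} states that
\begin{equation}\label{comp}
\sum_n\VW^{\mathrm{TT}}_{r,L,n}\,q^n\ =\ \frac{|H^1(S,\mu_r)|}{\prod_{m\ge1}(1-q^m)^{re(S)}}\ \sum_n\VW_{PGL_r,\gamma_n}(S)\,q^n.
\end{equation}
Thus \eqref{def} extends their invariant, normalised so that point-like instantons do not contribute. The proof uses a formula of independent interest, Proposition \ref{kai}. It says that the virtual localisation invariant is a linear functional of the pushforward to $B$ of the Behrend function. The rival invariant $\mathsf{vw}$ of \cite{TT1} is the value of the same pushforward at the origin.

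\subsection{Calculations}
Let $G$ be adjoint and let $H=K_S$ be ample. Theorem \ref{first} shows that the first nonzero term of the partition function comes from a single monopole, and equals
$$
\prod_i\left(\frac{1-d_i}{d_i}\right)^{h^0(K_S^{d_i})}.
$$
For $PGL_2$ this is the leading coefficient $(-2)^{-h^0(K_S^2)}$ found in \cite[Section 8]{TT1}.

\subsection{What remains open}
When $p_g(S)=0$ and there are strictly semistable objects, \eqref{def} may depend on the auxiliary stability. We do not determine the corrections from Levi subgroups which should remove this dependence. We prove \eqref{comp} only in the coprime case, and we do not prove S-duality.

\subsection{Notation}
Fix an embedding $G\subset SL_N$, and identify $\mathfrak g$ with $\mathfrak g^*$ by the trace form. The rank $N$ vector bundle associated to $E$ is always called $V$. We write $\t$ for the standard representation of $\C^*$ and $t=c_1(\t)$. Euler characteristics of Deligne-Mumford stacks weight each point by $1/|\!\Aut\!|$.

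We use $R$ for an excellent discrete valuation ring over $\C$, with uniformiser $\varpi$, generic point $\eta$ and closed point $0$. In Sections \ref{ssr} and \ref{bubble} it is complete with algebraically closed residue field, which suffices for valuative criteria. Sections \ref{ssr}--\ref{moduli} apply to a smooth polarised family of surfaces over a smooth affine base. We suppress the base, so $S_R$ need not be a product.

\section{Semistable reduction}\label{ssr}

\subsection{Stability}
A \emph{weighted reduction} of $(E,\phi)$ consists of a cocharacter of $G$ and a reduction of $E$, at the generic point of $S$, to the corresponding parabolic subgroup. We require $\phi$ to lie in its Lie algebra. It gives a filtration of $V$ by saturated $\phi$-invariant subsheaves $V_{\ge w}$. Its \emph{degree} is
\begin{equation}\label{degree}
\sum_ww\deg\gr_wV\ =\ \sum_w\deg V_{\ge w}.
\end{equation}
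We call $(E,\phi)$ \emph{semistable} if all these degrees are $\le0$. The next lemma is the argument of Ramanan and Ramanathan.

\begin{lem}\label{RR}
Let $U$ be a representation of $G$ and $M\subset U(E)$ a $\phi$-invariant subsheaf of rank 1. If the generic fibre of $M$ is not in the null cone, then $\deg M\le0$. If it is, then Kempf's optimal cocharacter defines a weighted reduction of degree $\ge c\deg M$ for some $c>0$. Neither the reduction nor $c$ depends on $H$.
\end{lem}

\begin{proof}
In the first case an invariant polynomial gives a nonzero map $M^{\otimes m}\to\cO_S$. In the second, Kempf's parabolic \cite{Ke} is defined over the function field of $S$. It contains the stabiliser of the line $M$, so its Lie algebra contains $\phi$.

By \cite[Proposition 1.12]{RR}, some semi-invariant of the Levi quotient is nonzero on the leading term of $M$, with character dual to a positive multiple of Kempf's cocharacter. Outside finitely many points this is a nonzero map $M^{\otimes m}\to\bigotimes_w(\det\gr_wV)^{\otimes m'w}$ with $m,m'>0$. Now take degrees.
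\end{proof}

Apply this to the determinant of an invariant subsheaf. It shows that all the Higgs vector bundles associated to a semistable $(E,\phi)$ are slope semistable. Conversely, if $(V,\phi)$ is slope semistable then $(E,\phi)$ is semistable by \eqref{degree}. In particular the notion does not depend on the embedding of $G$.

\subsection{Limits outside finitely many points}
For $\phi=0$ the following is due to Balaji \cite{Ba}.

\begin{prop}\label{langton}
Let $(E_\eta,\phi)$ be a semistable Higgs bundle on $S_\eta$ whose image in $B$ extends over $R$. After a finite extension of $R$, it extends over the complement in $S_R$ of finitely many points, with semistable special fibre.
\end{prop}

\begin{proof}
Let $\mathbb K$ be the function field of $S_R$ and $v$ the valuation along $S_0$. By a \emph{norm} on $V_{\mathbb K}$ we mean a function
$$
x\Big(\sum a_ie_i\Big)\ =\ \min_i\big(v(a_i)+x_i\big),
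$$
where $(e_i)$ is a basis of determinant 1 and the $x_i\in\Q$ sum to zero. The sections of $V_\eta$ with $x\ge c$ form a reflexive sheaf $F_{\ge c}$ on $S_R$. After adjoining a root of $\varpi$, the norm becomes a lattice with special fibre
$$
\overline V\ =\ \bigoplus_{c\in\Q/\Z}F_{\ge c}/F_{>c}.
$$
Call $x$ \emph{good} if $\phi$ preserves every $F_{\ge c}$ and every nonzero $F_{\ge c}/F_{>c}$ is a semistable Higgs sheaf of degree 0. The characteristic polynomial of $\phi$ is integral, so there is a $\phi$-invariant lattice. Langton's theorem for Higgs sheaves (\cite{La}, or \cite[Theorem 2.B.1]{HuL} applied to the spectral sheaf) then gives a good norm.

Choose a representation $U$ of $SL_N$ containing $SL_N/G$ as a nonzero closed orbit. Then $E_\eta$ is given by a section $\sigma$ of $U(V_\eta)$ annihilated by $\phi$. Each norm $x$ induces one on $U(V_{\mathbb K})$. Some homogeneous invariant of positive degree is a nonzero constant on $\sigma$, so $x(\sigma)\le0$.

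We claim that $x(\sigma)$ attains a maximum among good norms. For a fixed basis, the hyperplanes $x_i-x_j\in\Z$ triangulate the space of $(x_i)$. The good norms are the rational points of a union of \emph{closed} simplices, since extensions of semistable sheaves of degree 0 are semistable. Also $x(\sigma)=\min_\chi(\langle\chi,x\rangle+n_\chi)$, where $\chi$ runs over the weights of $U$ and $n_\chi\in\Z\cup\{\infty\}$. So its maximum on a simplex is attained at a rational point, and has denominator bounded in terms of $U$ alone. This proves the claim.

Let $x$ attain the maximum, and suppose that $x(\sigma)<0$. The leading term $\overline\sigma$ is then a section of $U(\overline V{}^{**})$ which lies in the null cone and is annihilated by $\phi$. By Lemma \ref{RR} for $SL_N$, its Kempf filtration has degree $\ge0$. Since $\overline V$ is semistable, every step has degree 0 and the graded pieces are semistable.

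By uniqueness, this filtration is preserved by the Galois group of the root extension. So it is compatible with the $\Q/\Z$-grading. Lift a homogeneous basis which splits it, with Kempf weights $w_i$, to a basis of $V_{\mathbb K}$. This basis diagonalises $x$. For small $\epsilon>0$ the norm with weights $x_i+\epsilon w_i$ is good. It is larger on $\sigma$, because $\overline\sigma$ has only positive weights. This is a contradiction.

So $x(\sigma)=0$. After adjoining the root of $\varpi$, the section $\sigma$ is therefore regular wherever $F_{\ge0}$ is locally free. It takes values in the closed orbit, so it defines the required $G$-bundle.
\end{proof}

\section{Bubbling}\label{bubble}

\subsection{Bubble trees}
Let $W\to T$ be a flat family of surfaces, $\sigma$ a section through its smooth locus, and $a$ a function on $T$. The \emph{expansion} of $W$ at $(\sigma,a)$ is the pullback of $\mathrm{Bl}_{\sigma\times0}(W\times\A^1)$ along the graph of $a$. Where $a=0$, it blows up $\sigma$ and glues a plane to the exceptional curve along its line at infinity $\ell_\infty$.

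A family of \emph{bubble trees} $\pi\colon W\to S\times T$ is, \'etale locally on $T$, an iterated expansion of $S\times T$. Equivalently it is locally pulled back from the universal family over a Fulton-MacPherson space $S[m]$ \cite{FM}. A fibre consists of a \emph{root}, which is a blow up of $S$, and \emph{bubbles}, which are blow ups of $\PP^2$. They meet along \emph{double lines}. We use the following facts from \cite{FM} and \cite[Section 2]{KKO}.
\begin{itemize}
\item Bubble trees form a smooth Artin stack $\FF$. The singular ones form a normal crossings divisor, with one branch $\{a=0\}$ for each double line. Along that line the universal family is $uv=a$.
\item The space $S[m]$ is projective. Forgetting a marked point contracts at most one bubble, to a point or to a double line. The contraction $c$ satisfies $c_*\cO=\cO$ after any base change.
\end{itemize}

\subsection{Bundles on bubble trees}
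A bundle on $W$ is \emph{admissible} if it is trivial on every double line. On the root it then descends to a bundle $E^\flat$ on $S$, which we also call its root. On each bubble it descends to a bundle on $\PP^2$ which is trivial on $\ell_\infty$. The \emph{charge} of the bubble is $c_2(V)\ge0$ there, and it is zero only for the trivial bundle.

\begin{defn}
A \emph{bubbled bundle} is a pair $(W,E)$, with $E$ admissible, such that every bubble of charge zero has at least two children.
\end{defn}

\begin{lem}\label{sections}
Let $V$ be any admissible vector bundle.
\begin{enumerate}
\item Restriction $H^0(W,V\otimes\omega_W^d)\to H^0(S,V^\flat\otimes K_S^d)$ is injective for $d=0$ and bijective for $d>0$.
\item In a family over $R$, a section of $V\otimes\omega^d$ on $W_\eta$ extends over $W$ if it extends over the generic point of the root of $W_0$.
\item If $n_x$ is the total charge above $x\in S$, there is an exact triangle $\bigoplus_x\cO_x^{\oplus n_x}[-1]\to R\pi_*V\to V^\flat$.
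\end{enumerate}
\end{lem}

\begin{proof}
A bundle on $\PP^2$ which is trivial on $\ell_\infty$ is trivial on the general line, so its negative twists have no sections. Hence a section of $V$ which vanishes on a component vanishes on its children.

Let $\ell_i$ denote the exceptional lines of a component. Then $\omega_W$ is $\cO(-2\ell_\infty+2\sum\ell_i)$ on a bubble and $\pi^*K_S(2\sum\ell_i)$ on the root. So for $d>0$ there are no sections on the bubbles, while those on the root come from $S$ and vanish on the $\ell_i$. This proves (1).

In (2), if the section had a pole then its leading term in $\varpi$ would be a nonzero section on $W_0$ vanishing on the root. For (3), filter $V$ by restricting it to larger and larger subtrees. Each bubble contributes $R\Gamma(\PP^2,V(-1))$. This lies in degree 1 and its dimension is the charge.
\end{proof}

\subsection{The Uhlenbeck cone}
Let $\cU_n$ be the affine ADHM quotient \cite{Na}. Its points are pairs, of total charge $n$, consisting of a rank $N$ bundle on $\PP^2$ framed along $\ell_\infty$ and an effective 0-cycle on $\C^2$. The smooth moduli space of framed torsion-free sheaves is projective over $\cU_n$.

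More generally, the ADHM quotient stack parametrises framed complexes with $h^0$ torsion-free, $h^1$ of finite length and no other cohomology \cite[Section 5]{BFG}. Its map to $\cU_n$ is semisimplification. So by Lemma \ref{sections}(3), a family of framed admissible bundles on bubble trees with root $\PP^2$ defines a morphism to $\cU_n$, given on points by
\begin{equation}\label{adhm}
(W,V)\ \longmapsto\ \Big(V^\flat,\,\sum n_xx\Big).
\end{equation}

The group $\C^2\rtimes\C^*$ of translations and dilations acts on $\cU_n\times(\C^2)^m$. Let $\mathcal C_{n,m}$ be the locus where the centre of mass is zero, with $\cU_n$ contributing the traces of its two ADHM matrices. Dilations make $\mathcal C_{n,m}$ an affine cone with positive weights. So any point other than the vertex has finite stabiliser. This applies to every bubble of a bubbled bundle, marked at its children. Working outwards from the root, we find that
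\begin{equation}\label{finker}
\Aut(W,E)\to\Aut(E^\flat)\quad\text{has finite kernel.}
\end{equation}

\subsection{Limits}

\begin{prop}\label{limit}
Let $(W_\eta,E_\eta)$ be a bubbled bundle, and fix an extension of its root over the generic point of $S_0$. After a finite extension of $R$ there is a family of bubbled bundles over $R$ extending both. Any two such families are uniquely isomorphic.

The bubbles of $W_0$ lie over limits of generic bubble points and singular points of the reflexive extension of $V_\eta^\flat$. The same statements hold for vector bundles with determinant $\pi^*L$.
\end{prop}

\begin{proof}
By Lemma \ref{sections}(2), the $G$-structure or the identification of the determinant extends automatically. So we need only extend $V$.

\smallskip\noindent\emph{A local step.} Let $x$ be a smooth point of the special fibre of a family of bubble trees over $R$. Let $F$ be an $R$-flat sheaf near $x$, with $F_\eta$ locally free and $F_0$ torsion-free. Let $n$ be the length of $F_0^{**}/F_0$ at $x$. Suppose we are also given $m$ generically distinct sections through $x$, and that $n\ge1$ or $m\ge2$.

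Identify the completed local ring with $R[[u,v]]$. Let $F_0'\subset\cO_{\PP^2}^{\oplus N}$ be the framed sheaf which agrees with $F_0\subset F_0^{**}$ at the origin and is trivial elsewhere. Its framed deformations are unobstructed. The map
$$
\Ext^1(F_0',F_0'(-1))\longrightarrow H^0\big(\mathcal Ext^1(F_0',F_0')\big)
$$
is onto, because $H^2(\mathcal Hom(F_0',F_0')(-1))=0$. So framed deformations are smooth over deformations of the completed stalk. Hence there is a framed family $F'$ on $\PP^2_R$ whose completion at the origin is that of $F$.

Let $c\in\varpi R^2$ be the centre of mass of $F'$ and the sections. Translating by $c$ gives an $R$-point of $\mathcal C_{n,m}$ whose closed point is the vertex and whose generic point is not. So after extending $R$ there is an integer $a>0$ such that, in the coordinates
$$
g(u,v)\ =\ \varpi^{-a}\big((u,v)-c\big),
$$
it converges to a point other than the vertex. By properness over $\cU_n$ we get a framed torsion-free family $F''$ with $g^*F''_\eta=F'_\eta$.

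The map $g$ extends to a morphism to $\PP^2_R$ from the expansion of $\PP^2_R$ at $(c,\varpi^a)$. It is an isomorphism on the bubble, and it maps the root of the special fibre onto $\ell_\infty$. So $g^*F''$ is locally free along this root and trivial on it.

The generic isomorphism $g^*F''_\eta\cong F'_\eta$ extends over the complement of the origin in $\PP^2_R$. Indeed the leading term of a pole would be a nonzero constant matrix which vanishes on $\ell_\infty$, and the same applies to the inverse. By formal gluing, $g^*F''$ and $F$ therefore define a sheaf on the expansion of the original family at $(c,\varpi^a)$. It is locally free and trivial along the new double line.

Since we reached a point other than the vertex, $n+m$ is strictly smaller at every point of the new bubble. For the same reason, this bubble has positive charge or has at least two points which are singular or marked.

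\smallskip\noindent\emph{Existence.} Start with the reflexive extension of $V^\flat_\eta$ to $S_R$, marked at the closures of the generic bubble points. Repeat the local step until the sheaf is locally free and the marked sections are disjoint.

Now expand at each marked section with parameter $0$. This attaches a copy of $\PP^2_R$. Its generic fibre is identified, up to translation and dilation, with the blow down of the corresponding bubble of $W_\eta$. That bubble is marked at its children, and its bundle is framed by the fibre of $V$ along the section. Choose the identification so that the resulting point of $\mathcal C_{n,m}$ converges to a point other than the vertex. The bundle extends to a framed torsion-free family, which we glue in using the framing.

Apply the local step again, and continue along the tree of $W_\eta$. In the end every singular or marked point has become a double line, so we obtain a bubbled bundle.

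\smallskip\noindent\emph{Uniqueness.} Given two extensions $(W_i,E_i)$, choose generically distinct sections which exhibit $W_i$ as an $R$-point of $S[m_i]$. Their limit in $S[m_1+m_2]$ is a family $W_3$ with contractions $c_i\colon W_3\to W_i$ which are isomorphisms over $\eta$. The bundles $c_i^*E_i$ are admissible, so they are isomorphic by Lemma \ref{sections}(2).

A bubble of $W_3$ survives in $W_i$ exactly when it has positive charge, or at least two branches above it have positive total charge. This does not depend on $i$. So $c_1$ and $c_2$ have the same fibres, and $c_{i*}\cO=\cO$ identifies $(W_1,E_1)$ with $(W_2,E_2)$. The isomorphism is unique by flatness.
\end{proof}

\section{Moduli of Higgs bundles on bubble trees}\label{moduli}

\subsection{The stack}
The derived stack of $G$-bundles on the fibres of the universal family over $\FF$ has relative tangent complex $R\Gamma(W,\ad E)[1]$, so it is quasi-smooth. Fix a type $\gamma$, whose characteristic numbers we now compute on $W$, and a large constant $c$. Let $\cM$ be the substack of bubbled bundles of type $\gamma$ with $\mu_{\max}(V^\flat)\le c$.

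This is open, because its complement is constructible and closed under specialisation. Here we use that charges are additive and nonnegative, and that a subsheaf of the generic root specialises to one of the same rank and degree.

It is also of finite type. Since $c_2(V^\flat)\le c_2(V)$, the roots are bounded by Maruyama's theorem \cite[Section 3.3]{HuL}. This bounds the total charge, hence the number of bubbles and the framed bundles on them. The $G$-structures are sections of an associated affine bundle.

Define the charge of a double line to be the total charge above it. Let $D_k$ be the sum of the boundary branches whose double lines have charge $k$. Let $\mathcal D_k$ be the divisor in the universal surface formed by everything above these lines. They define line bundles $\cO(D_k)$ and $\cO(\mathcal D_k)$. Charges of double lines strictly decrease away from the root. So for $0\ll b_1\ll b_2\ll\dots\ll b$, the line bundle
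$$
\mathcal A\ =\ \cO\Big(bH-\sum b_k\mathcal D_k\Big)
$$
is ample on every component of every $W$.

Now $\FF$ is a full substack of the stack of flat families over $S$, and monomorphisms of finite type are quasi-affine. So the usual Hilbert and Quot schemes present the classical truncation of $\cM$ as the quotient of a quasi-projective scheme by a linear action of a general linear group. The same holds for the stacks built from $\cM$ below. In particular their diagonals are affine.

Let $\FF^{(j)}$ be the stack of bubble trees with a set of $j$ marked double lines. It is smooth, and finite over $\FF$. Put
$$
\cM^\bullet\ =\ \bigsqcup_{j\ge0}\cM\times_\FF\FF^{(j)},
$$
using derived fibre products. The terms with $j>0$ will remove the boundary from the count by inclusion-exclusion.

The obstruction sheaf $\Ob$ of $\cM^\bullet$ is a quotient of the sheaf with fibres $H^2(W,\ad E)$. So the classical truncation $\Spec\Sym\Ob$ of $T^*[-1]\cM^\bullet$ is closed in the stack of objects of $\cM^\bullet$ equipped with a Higgs field
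$$
\phi\ \in\ H^0(W,\ad E\otimes\omega_W)\ =\ H^0(S,\ad E^\flat\otimes K_S).
$$
The two agree where $W=S$. We let
$$
\cN\ \subset\ T^*[-1]\cM^\bullet
$$
be the locus where $(E^\flat,\phi)$ is semistable. It is open for the same reason as before. Semistability gives $\mu_{\max}(V^\flat)\le(N-1)\max(\deg K_S,0)$, so $\cN$ does not depend on $c$. By Lemma \ref{sections}(1) and base change, the Hitchin map $h\colon\cN\to B$ is a morphism.

\begin{lem}\label{frame}
Let $D\subset S$ be an effective divisor of sufficiently large degree. On the open substack of $\cM$ with no bubbles over $D$, the restriction map to $\Bun_G(D)$ is separated and Deligne-Mumford.
\end{lem}

\begin{proof}
Take $D$ so large that $\Hom(V_1^\flat,V_2^\flat(-D))=0$ for any two roots. Consider an isomorphism between the generic fibres of two $R$-points which extends over $D_R$. If it had a pole along $S_0$, its leading term would be a nonzero element of this group. So it has no pole, nor does its inverse, and it extends by Proposition \ref{limit}. The relative diagonal is therefore proper and affine, hence finite.
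\end{proof}

\subsection{Positive line bundles}
Let $F_n$ be the stack of ways to attach bubbles of total charge $n$ to a fixed bundle at a fixed point. It is a proper Deligne-Mumford stack, by \eqref{finker} and the proof of Proposition \ref{limit}. A root and a 0-cycle $\sum n_xx$ give a map $\prod_xF_{n_x}\to\cM$. We call these maps \emph{bubble fibres}.

Let $\cP\to\cM^\bullet$ be an iterated bundle of complete flag varieties of vector bundles. A rational line bundle on $\cP$ is \emph{positive} if it is ample on the base change of $\cP$ to every bubble fibre. On a Deligne-Mumford stack, ample means that a power descends to an ample line bundle on the coarse space.

\begin{lem}\label{pos}
Positive line bundles exist, and positivity is preserved by small perturbations.
\end{lem}

\begin{proof}
We show by induction that $\cO(-\sum a_kD_k)$ is ample on $F_n$ for $0\ll a_1\ll a_2\ll\cdots$. Applying \eqref{adhm} to the first bubble gives a morphism
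$$
F_n\longrightarrow\big[(\mathcal C_{n,0}\setminus0)/\C^*\big].
$$
The product of the smoothing parameter of the first double line and a linear coordinate on the bubble is invariant under dilations. So $\cO(-D_n)$ is the pullback of the ample bundle $\cO(1)$.

The $G$-structure on a framed bundle is determined by the framing. So each fibre of this morphism is the image of a finite map from some $\prod F_{n_i}$, with all $n_i<n$. By induction $\cO(-\sum_{k<n}a_kD_k)$ is relatively ample, and we take $a_n$ large.

Finally, twist by a small multiple of a relatively ample line bundle for $\cP\to\cM^\bullet$. Bubble fibres form finitely many bounded families. So the smallness required here, and for perturbations, is uniform.
\end{proof}

\subsection{Auxiliary stability}
Let $\cY\subset T^*[-1]\cP$ be the open substack whose classical truncation is $\cP\times_{\cM^\bullet}\cN$. A \emph{filtration} of $y\in\cY$ is a map $f\colon[\A^1/\Gm]\to\cY$ with $f(1)=y$. It is \emph{nontrivial} if $\Gm\to\Aut f(0)$ is nontrivial. For a line bundle $\cL$, let $\wt_\cL(f)$ be the order of vanishing at $0$ of a nonzero invariant rational section of $f^*\cL$.

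We call $y$ \emph{$\cL$-semistable} if every filtration has $\wt_\cL\ge0$, and \emph{$\cL$-stable} if every nontrivial filtration has $\wt_\cL>0$.

\begin{defn}
An \emph{auxiliary stability} is a pair $(\cP,\cL)$, with $\cL$ positive, such that every $\cL$-semistable point of $\cY$ is $\cL$-stable. We write $X\subset\cY$ for the stable locus.
\end{defn}

\begin{lem}\label{finite}
Given line bundles $\cL_1,\dots,\cL_m$ on $\cY$, there is a finite set $\Xi\subset\Z^m$ with the following property. The weight vector of any nontrivial filtration of any $y$ is a nonempty positive combination of weight vectors, lying in $\Xi$, of nontrivial filtrations of $y$.
\end{lem}

\begin{proof}
Write $\cY=[Q/GL]$ with $Q$ locally closed in a projective space. A filtration is given by a point $z\in Q$ over $y$ and a cocharacter $\lambda$ of a fixed maximal torus such that $\lim\lambda\cdot z$ lies in $Q$. Choose a fan of strictly convex cones refining the hyperplanes on which two weights of the ambient representation agree.

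Suppose $\lambda$ is in the relative interior of a cone. Then the limit along each ray of that cone has $\lim\lambda\cdot z$ in its orbit closure, so it lies in $Q$. The weights are linear on the cone. There are finitely many rays, and the weights take finitely many values on the fixed locus of each.
\end{proof}

For $m\gg0$ the spaces $H^0(W,V\otimes\mathcal A^m)$ generate $V\otimes\mathcal A^m$ and form a vector bundle $\cV$ on $\cM$. By \eqref{finker}, a nontrivial cocharacter of $\Aut(W,E)$ acts nontrivially on $\cV$. Lemma \ref{finite} now gives the following.
\begin{enumerate}
\item[(A)] Suppose $\cP$ includes the flag bundle $\Fl(\cV)$. Twisting a positive $\cL$ by a small general combination of the tautological line bundles of $\Fl(\cV)$ gives an auxiliary stability. In particular auxiliary stabilities exist.
\item[(B)] A small perturbation of an auxiliary stability does not change $X$.
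\item[(C)] Let $\cP'\to\cP$ be a further iterated flag bundle. Twisting the pullback of an auxiliary stability by a small relatively ample class gives another one, whose stable locus is the preimage of $X$.
\end{enumerate}

\subsection{Properness}
We follow the method of \cite{HL, HLH}. Let $Y$ be one of
\begin{equation}\label{Y}
\A^1,\qquad\Spec R[x],\qquad\Spec R[x,y]/(xy-\varpi),
\end{equation}
where $\Gm$ acts on $x$ and $y$ with weights $1$ and $-1$. In the second case we put $y=\varpi$ instead. Let $0\in Y$ be the closed fixed point.

\begin{lem}\label{fill}
Let $f\colon[(Y\setminus0)/\Gm]\to\cY$ be a morphism and let $\cL$ be positive. Suppose that the root extends equivariantly, as a Higgs bundle, over all but finitely many points of $S\times0$, and is semistable there. Then $f$ extends equivariantly over a normal Deligne-Mumford stack $\Sigma$, which is proper over $Y$ and isomorphic to it over $Y\setminus0$. The line bundle $\cL$ is ample on the fibre $\Sigma_0$, and every point of $\Sigma_0$ has the given root.

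When $\dim Y=2$, such an extension of the root always exists.
\end{lem}

\begin{proof}
Choose $D$ as in Lemma \ref{frame}, missing the exceptional points of $S\times0$ and the limits of the bubble points. The extended root gives a map $Y\to\Bun_G(D)$. Let $\Sigma$ be the normalisation of the closure of $Y\setminus0$ in the separated Deligne-Mumford stack $\cP\times_{\Bun_G(D)}Y$.

Apply Proposition \ref{limit} to arcs in $Y$ with generic point in $Y\setminus0$. It shows that $\Sigma$ is proper over $Y$. It also shows that the points of $\Sigma_0$ have the given framed root, and have bubbles only over a fixed finite set. So $\Sigma_0$ is finite over the union of the images of finitely many bubble fibres in $\cP$. These map finitely to the framed stack, so $\cL$ is ample on $\Sigma_0$. The Higgs field extends in codimension 1 by Lemma \ref{sections}(2), and hence everywhere by normality.

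Now let $\dim Y=2$. By equivariance, the bubble points of $f$ lie over a subscheme $Z\subset S_R$ which is finite over $R$. Away from $Z$, let $\widetilde V$ be the reflexive extension of $V$. Then $(x,y)$ is a regular sequence on it. So $\widetilde V/y$ is the Rees module of a $\phi$-invariant filtration of a semistable root, with associated graded $\widetilde V/(x,y)$.

The graded pieces have degree 0. In the second case of \eqref{Y}, they are flat limits of summands of the semistable root at $x=0$ over $\eta$. In the third, $\widetilde V/x$ filters another semistable root with the same pieces in the opposite order, so the partial sums of their degrees are both $\le0$ and $\ge0$.

By semistability the steps of the filtration are therefore saturated in codimension 1, with semistable quotients. So $\widetilde V$ is locally free at all but finitely many points of $S\times0$. The $G$-structure and the Higgs field extend there by Hartogs' theorem.
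\end{proof}

\begin{thm}\label{proper}
For any auxiliary stability, $X$ is an open Deligne-Mumford substack of $\cY$, and $h\colon X\to B$ is proper.
\end{thm}

\begin{proof}
We first compute weights in Lemma \ref{fill} when $\dim Y=2$. A suitable power $\cL^m$ on $\Sigma$ is generated by $I\cdot e$. Here $I\subset\cO_Y$ is an invariant ideal which is trivial off $0$, and $e$ is a generator of some weight $-c$. The coarse space of $\Sigma$ is the blow up of $I$. Invariant ideals are monomial; let $x^a$ and $y^b$ be the least pure powers in $I$.

The strict transform of the $x$-axis defines a filtration, after a ramified cover whose degree we divide out. Its weight is $(c-a)/m$. In the second case of \eqref{Y}, the generic filtration has weight $c/m$. In the third, the $y$-axis gives a filtration of weight $(-c-b)/m$. If $a=0$ then $I=\cO_Y$, and $\Sigma=Y$ by purity of the branch locus.

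\smallskip\noindent\emph{Openness.} Let $\|f\|^2$ be the sum of the squares of the weights of a filtration $f$ on the generic fibre of the root of $f(0)$. This is positive definite by \eqref{finker}. Put $\mu=-\wt_\cL/\|\cdot\|$.

We use \cite[Theorem A]{HL}. For a stack of finite type with affine diagonal in characteristic 0, it says that such a $\mu$ defines a $\Theta$-stratification provided the following holds. For an $R$-point with unstable generic fibre, the maximum of $\mu$ does not decrease on specialising; and if it is unchanged, a maximising filtration extends over an extension of $R$.

This is the second case above. The two filtrations have the same norm and $c-a\le c$, with equality only if $\Sigma=Y$. So $X$ is the open stratum of a $\Theta$-stratification of $\cY$.

\smallskip\noindent\emph{Existence of limits.} By Propositions \ref{langton} and \ref{limit}, Lemma \ref{sections}(2) and the properness of $\cP\to\cM$, the map $\cY\to B$ satisfies the existence part of the valuative criterion. This property passes to the open stratum of a finite $\Theta$-stratification, by the semistable reduction theorem \cite[Theorem 6.5]{AHH}.

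\smallskip\noindent\emph{Separatedness.} Two $R$-points of $X$ with an isomorphism between their generic fibres give the third case of \eqref{Y}. If $\Gm$ acted nontrivially on the central root, both axes would give nontrivial filtrations of stable points. Their weights would be positive, but their sum is $-(a+b)/m$. So the action is trivial, which means that the two extensions of the root over the generic point of $S_0$ agree. The isomorphism therefore extends by Proposition \ref{limit}. The diagonal of $X$ is thus proper and affine, so $X$ is also Deligne-Mumford.
\end{proof}

\section{The Vafa-Witten invariant}

\subsection{Localisation}

\begin{thm}\label{main}
For every $(S,H,G,\gamma)$ and every auxiliary stability, $X$ has a $\C^*$-equivariant symmetric perfect obstruction theory with $\Ob_X=\Omega_X\otimes\t$. The fixed locus $X^{\C^*}$ is compact.
\end{thm}

\begin{proof}
The stack $T^*[-1]\cP$ has a $(-1)$-shifted symplectic form \cite{Ca}, on which $\C^*$ acts with weight 1. On the Deligne-Mumford open substack $X$, self-duality puts the tangent complex in degrees $[0,1]$. This gives the obstruction theory \cite[Section 3.2]{PTVV}. The fixed locus lies over $0\in B$, so it is compact by Theorem \ref{proper}.
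\end{proof}

\begin{defn}
The Vafa-Witten invariant $\VW_{G,\gamma}(S)$ is given by \eqref{def}, using virtual localisation \cite{GP}. Here $\Fl$ is the fibre of $\cP\to\cM^\bullet$, taken separately over each connected component.
\end{defn}

We write $\int_{[X]^{\vir}}$ for the localised integral.

\begin{cor}\label{deform}
For a smooth polarised family of surfaces over a smooth connected affine base, with locally constant type $\gamma$, there is an auxiliary stability on the whole family. For any such choice, $\VW_{G,\gamma}$ is constant on the fibres.
\end{cor}

\begin{proof}
Apply Section \ref{moduli} over the base. By the invariance of plurigenera, $B$ is a vector bundle over it. So $X^{\C^*}$ is proper over the base. The relative shifted cotangent bundle gives a relative obstruction theory and a virtual normal bundle which restrict to those of the fibres. The result follows from \cite[Proposition 7.2]{BF} and conservation of number.
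\end{proof}

\subsection{A formula using the Behrend function}
Let $\alpha$ be a $\C^*$-invariant constructible function. Let $c_j(\alpha)$ be the $j$-dimensional part of its equivariant Chern-Schwartz-MacPherson class \cite{Oh}, and put
$$
\kappa(\alpha)\ =\ \sum_j(-t)^jc_j(\alpha).
$$
On a Deligne-Mumford quotient stack we define these classes in the usual way, sending the Euler obstruction of a subvariety to its Chern-Mather class. Ohmoto's theorem, applied to an atlas, shows that they commute with representable projective pushforward. The next result is an equivariant form of Behrend's theorem \cite{Be}; compare the description of these classes in \cite{AMSS}.

\begin{prop}\label{kai}
Let $X$ be a Deligne-Mumford quotient of a quasi-projective scheme by a linear group action, with a commuting linear $\C^*$ action. Suppose it has a proper equivariant map $h\colon X\to B$ and an equivariant symmetric obstruction theory with $\Ob_X=\Omega_X\otimes\t$. If $\nu_X$ is its Behrend function, then
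$$
\int_{[X]^{\vir}}1\ =\ \frac{\kappa(h_*\nu_X)|_0}{e(B)}\,,
$$
where $e(B)$ is the equivariant Euler class of the representation $B$.
\end{prop}

\begin{proof}
Embed $X$ equivariantly in a smooth Deligne-Mumford stack $M$. The virtual cycle is the intersection of the obstruction cone in $\Omega_M|_X\otimes\t$ with the zero section. By \cite[Section 4]{Be}, this cone is a sum $\sum m_Y[N^*_{Y/M}]$ of conormal cycles, and $\nu_X=\sum(-1)^{\dim Y}m_Y\mathrm{Eu}_Y$.

The cycle $N^*_{Y/M}$ contributes the pushforward of $e(\widetilde\Omega_Y\otimes\t)$ from the Nash blow up of $Y$, where $\widetilde\Omega_Y$ is the Nash cotangent bundle. This is $(-1)^{\dim Y}\kappa(\mathrm{Eu}_Y)$. Hence $[X]^{\vir}=\kappa(\nu_X)$.

It remains to show that $h_*\kappa=\kappa h_*$, even though $h$ is not representable. By noetherian induction it is enough to check this on the indicator function of some dense invariant open subset of each invariant integral closed substack $Y$.

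Choose a smooth variety $Y'$, projective over $B$, with an equivariant birational morphism to the coarse space of $Y$. Choose it with an invariant simple normal crossings divisor $D'$, outside which this morphism is an open embedding and $Y$ is an \'etale gerbe. By Abhyankar's lemma, the normalised main component of the pullback of $Y$ to $Y'$ is toroidal and log \'etale over $(Y',D')$.

Let $(Y'',D'')$ be a toroidal resolution of it. This is representable over $X$, and its log tangent bundle is pulled back from $Y'$. The class of the complement of a normal crossings divisor is the Chern class of the log tangent bundle. So $\kappa(1_{Y''\setminus D''})$ pushes forward to $\kappa(1_{Y'\setminus D'})$ divided by the order of the generic stabiliser, as required.
\end{proof}

Under a smooth morphism of relative dimension $d$, the Behrend function pulls back with the sign $(-1)^d$. So an iterated flag bundle with fibre $\Fl$ multiplies the integral by $(-1)^{\dim\Fl}e(\Fl)$.

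\begin{cor}\label{flags}
The operation $\mathrm{(C)}$ does not change $\VW_{G,\gamma}$. If $\cN$ has finite stabilisers, then $\VW_{G,\gamma}=\int_{[\cN]^{\vir}}1$ for every auxiliary stability.
\end{cor}

\begin{proof}
The first statement is the remark above. In the second there are no nontrivial filtrations, so $X=\cY$ is an iterated flag bundle over $\cN$.
\end{proof}

\section{Wall crossing}

\begin{thm}\label{indep}
If $p_g(S)>0$ then $\VW_{G,\gamma}(S)$ is independent of the auxiliary stability and of the polarisation.
\end{thm}

The embedding $G\subset SL_N$ was used only to construct examples of auxiliary stabilities, so the invariant is independent of that too. The proof combines a master space \cite{Mo} with a cosection induced by a 2-form, as in \cite{KL, Th}. Fix $0\ne\theta\in H^0(K_S)$.

\subsection{Changing the auxiliary stability}
Given two auxiliary stabilities, pull them back by (C) to the fibre product of their flag bundles and $\Fl(\cV)$. By Corollary \ref{flags} we may thus assume that they are given by integral line bundles $\cL_\pm$ on the same $\cP$. Let $X_\pm$ be their stable loci.

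On $\mathrm{Proj}_\cP\Sym(\cL_+\oplus\cL_-)$ the line bundle $\cO(1)$ is positive, and it restricts to $\cL_\pm$ on the two sections. Perturb it using (A). By (B) the resulting stable locus $\mathbb M$ meets the two sections in $X_\pm$. Theorems \ref{proper} and \ref{main} apply to $\mathbb M$. It has a second action, of a torus $\C^*_z$ which rotates the $\PP^1$ fibres and acts trivially on $B$.

\begin{lem}
Let $F$ be a component of the fixed locus of $\C^*\times\C^*_z$ on $\mathbb M$ which lies outside $X_\pm$. Then $[F]^{\vir}=0$.
\end{lem}

\begin{proof}
A finite cover of $\C^*_z$ acts by automorphisms of the universal $(W,E,\phi)$ over $F$. The action is nontrivial at every point, since it undoes the rotation of $\PP^1$. It grades the perfect complex $\mathcal F=R\pi_*V$ on $S\times F$. Let $\xi$ be the grading operator. Away from the bubbles, $\xi$ is a section of $\ad E^\flat$ which commutes with $\phi$. By \eqref{finker} we have $\tr\xi^2>0$.

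The functor $R\pi_*$ defines a morphism of derived stacks from $\mathbb M$ to the stack of perfect complexes on $S$. So we get an invariant cosection, given on fibres by
$$
\Ob_{\mathbb M}|_F\longrightarrow\Ext^2_S(\mathcal F,\mathcal F)\longrightarrow\C,\qquad o\longmapsto\int_S\tr(\xi\circ o)\wedge\theta.
$$
It factors through the obstruction space of $\cM^\bullet$, on which it is Serre dual to a Higgs field. By testing on local cohomology classes at general points of $S$, we see that this Higgs field is $\xi\theta$.

Consider the exact triangle of tangent complexes for the projection from a shifted cotangent bundle to its base. It shows that the cosection vanishes at a point only if $\xi\theta=[\zeta,\phi]$ for some $\zeta\in H^0(\ad E^\flat)$. That would give
$$
\tr(\xi^2)\,\theta\ =\ \tr\big(\xi[\zeta,\phi]\big)\ =\ \tr\big(\zeta[\phi,\xi]\big)\ =\ 0,
$$
which is false. So the cosection is surjective. Being invariant, it is surjective on the fixed part of $\Ob_{\mathbb M}|_F$. Hence $[F]^{\vir}=0$ by \cite{KL}.
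\end{proof}

Let $z$ be the equivariant parameter of $\C^*_z$. The normal line bundles $N_\pm$ of the two sections have Euler classes $\pm z+x_\pm$, where $x_\pm$ does not involve $z$. The virtual normal bundle of $X_\pm\subset\mathbb M$ is $N_\pm-N_\pm^*\otimes\t$. So localisation gives
$$
\int_{[\mathbb M]^{\vir}}1\ =\ \sum_\pm\int_{[X_\pm]^{\vir}}\left(\frac t{\pm z+x_\pm}-1\right).
$$
Computing the left hand side by pushing forward to $B$ shows that it lies in $\Q[z,t^{\pm1}]$. Expand the right hand side in powers of $z^{-1}$. The coefficient of $z^{-1}$ must vanish, so $\int_{[X_+]^{\vir}}1=\int_{[X_-]^{\vir}}1$.

\subsection{Changing the polarisation}
Let $H_s$, $s\in[0,1]\cap\Q$, be a segment of ample classes. The roots which are $H_s$-semistable for some $s$ form a bounded family. Indeed the Harder-Narasimhan factors of $V^\flat$ have bounded slopes. The Bogomolov inequality and the Hodge index theorem then bound their Chern classes, uniformly in $s$. Semistable sheaves with fixed Chern classes are uniformly bounded along such a segment \cite{MW}.

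A saturated subsheaf of nonnegative $H_s$-degree has nonnegative $H_0$-degree or $H_1$-degree. By Grothendieck's lemma \cite[Lemma 1.7.9]{HuL}, such subsheaves have finitely many first Chern classes. These define finitely many rational walls. So it is enough to compare $H=H_s$ with a class $H'$ in an adjacent open interval. Using primes for objects defined by $H'$, we then have $\cY'\subset\cY$.

A filtration in $\cY$ induces a weighted reduction of the root. We claim that a point $y\in\cY\setminus\cY'$ has a filtration of positive $H'$-degree. Its root has an invariant subsheaf of positive $H'$-degree, and so of nonnegative $H$-degree. By Lemma \ref{RR} it has a weighted reduction with the same two properties. The associated graded is therefore $H$-semistable. Apply Lemma \ref{fill} to its Rees family over $\A^1$. This lifts a multiple of the reduction to a filtration of $y$, proving the claim.

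For $y\in\cY'$, on the other hand, every filtration in $\cY$ has $H'$-degree $\le0$. Equality holds exactly when the filtration lies in $\cY'$.

Rescale $H'$ to be very ample, and consider the line bundle on $\cM$ with fibres
$$
\det R\Gamma(W,V)\otimes\det R\Gamma(W,V(-H'))^{-1}.
$$
It can be computed on a curve in $|H'|$ which misses the bubbles. So it is trivial on bubble fibres. By Riemann-Roch, either it or its dual has weight equal to minus the $H'$-degree on every filtration. Call this line bundle $\mathcal T$.

Let $(\cP,\cL)$ be an auxiliary stability for $H$ chosen as in (A), generically enough to be one for $H'$ too. By Lemma \ref{finite}, for $m\gg0$ a point is $(\cL\otimes\mathcal T^m)$-stable exactly when $(\wt_{\mathcal T},\wt_\cL)$ is lexicographically positive on its nontrivial filtrations. So $\cL\otimes\mathcal T^m$ is an auxiliary stability for $H$, and its stable locus is the $\cL$-stable locus of $\cY'$. The invariants for $H$ and $H'$ therefore agree. This proves Theorem \ref{indep}. \qed

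\section{Comparison with the $SU(r)$ invariant}

\begin{thm}\label{compare}
Let $S$ be any smooth connected projective surface, let $r\ge2$, and suppose that $\gcd(r,\deg L)=1$. Then \eqref{comp} holds.
\end{thm}

In this section $E$ denotes a vector bundle of rank $r$ with fixed determinant, and $\ad E$ its trace-free endomorphisms. We divide out the scalar automorphisms $\mu_r$. Slope semistability now implies stability, so Corollary \ref{flags} applies.

We have $H^1(W,\mu_r)=H^1(S,\mu_r)$, and classes in $H^2(W,\mu_r)$ are detected on $S$ and on the double lines. So the stack $\widetilde\cN_n$ defined like $\cN$, using vector bundles with determinant $\pi^*L$ and $c_2=n$, is a finite \'etale cover of degree $|H^1(S,\mu_r)|$ of the stack for $(PGL_r,\gamma_n)$.

Let $\cN_n^{\mathrm{TT}}$ be the moduli space of \cite{TT1}. It is quasi-projective and proper over $B$, and Proposition \ref{kai} applies to it by \cite[Theorem 6.1]{TT1}. Put $P=\prod_{m\ge1}(1-q^m)^{-r}$. It is therefore enough to prove the identity
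\begin{equation}\label{fun}
\sum_nq^n\,h_*\nu_{\cN^{\mathrm{TT}}_n}\ =\ P^{e(S)}\sum_nq^n\,h_*\nu_{\widetilde\cN_n}
\end{equation}
of functions on $B$.

\subsection{Reduction to one Higgs bundle}
Fix a stable Higgs bundle $(E,\phi)$ on $S$ and a finite set $Z\subset S$. Let $a_n(Z)$ be the Euler integral of the Behrend function of $\cN^{\mathrm{TT}}$ over the $\phi$-invariant subsheaves of $E$ of colength $n$ with quotient supported in $Z$. Let $b_n(Z)$ be the Euler integral of the Behrend function of $\widetilde\cN$ over the points with root $(E,\phi)$ whose bubbles have total charge $n$ and lie over $Z$. We will show that their generating series satisfy
\begin{equation}\label{local}
a(Z)\ =\ P^{|Z|}\,b(Z).
\end{equation}

This implies \eqref{fun}. For let $a^\circ$ and $b^\circ$ be the contributions with support exactly $Z$. M\"obius inversion turns \eqref{local} into
$$
a^\circ(Z)\ =\sum_{Z_1\cup Z_2=Z}b^\circ(Z_1)\,(P-1)^{|Z_2|}.
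$$
Integrate over all $Z$, using $\sum_k\binom{e(S)}k(P-1)^k=P^{e(S)}$. Then integrate over the $(E,\phi)$ in a fibre of $h$.

\subsection{A common potential}
We write both Behrend functions as vanishing cycles of the same function. To do so we remove the obstructions by an elementary modification along a curve.

Choose a smooth very ample curve $C$ which misses $Z$ and satisfies $H^0(\ad E\otimes K_S(-C))=0$. Choose an exact sequence $0\to M'\to E|_C\to M\to0$, with $M$ a line bundle, such that
\begin{enumerate}
\item no nonzero section of $\ad E\otimes K_S|_C$ or $\ad E\otimes K_S(C)|_C$ preserves $M'$;
\item $H^1(M'^*\otimes M)=0=H^0(M'\otimes M^*(C))$.
\end{enumerate}
A nonzero trace-free matrix does not preserve the general hyperplane. So (1) can be arranged by prescribing $M'$ at finitely many points. This is possible for $\deg M\gg0$, and then (2) holds too.

Let $E'=\ker(E\to M)$. A section of $\ad E'\otimes K_S$ is a section of $\ad E\otimes K_S(C)$. By (1) its polar part vanishes, and then so does its restriction to $C$. Hence
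\begin{equation}\label{unob}
H^0(\ad E'\otimes K_S)\ =\ 0.
\end{equation}

The bundle $E'|_C$ has the subbundle $M(-C)$. By (2), the smooth stack of bundles on $C$ with a line subbundle is unramified over $\Bun(C)$ at this point. Take $D=mC$ with $m\gg0$; the map $\Bun(D)\to\Bun(C)$ is smooth. Choose a smooth chart $U\to\Bun(D)$, with base point $E'|_D$, in which this branch is cut out transversally by functions $s_1,\dots,s_c$.

Let $A_n$ be the space of torsion-free sheaves with determinant $L(-C)$, with $c_2=c_2(E')+n$ and with $\mu_{\max}\le\mu_{\max}(E')$, which are locally free along $C$ and are equipped with a lift to $U$ of their restriction to $D$. Let $\widetilde A_n$ be the analogous stack of bubbled bundles. Both are of finite type, and they are separated by the proof of Lemma \ref{frame}. They share the open subspace $A_n^\circ$ of bundles on $S$. Define
$$
f\ =\ \sum_iz_is_i\qquad\text{on}\quad A_n\times\C^c\quad\text{and}\quad\widetilde A_n\times\C^c.
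$$

Let $K_n\subset A_n$ and $\widetilde K_n\subset\widetilde A_n$ be the compact loci of objects which agree with the framed bundle $E'$ outside $Z$. By \eqref{unob} and Lemma \ref{sections}(1), $A_n$ is smooth near $K_n$, and $\widetilde A_n$ is smooth over $\FF$ near $\widetilde K_n$.

Elementary modification identifies objects with a quotient line bundle on $C$ and objects with a line subbundle on $C$. This holds over any derived base. So by (2), near these compact loci, the derived zero locus of $(s_i)$ is smooth over the derived stack of sheaves, or of bubbled bundles, with determinant $L$. Its $(-1)$-shifted cotangent bundle has classical truncation $\mathrm{Crit}(f)$. Therefore $\mathrm{Crit}(f)$ is smooth over the corresponding stack of Higgs pairs. The same holds after base change to $\FF^{(j)}$.

Under this description a Higgs field corresponds to the conormal vector given by its residue along $C$, when it is regarded as a section of $\ad E'\otimes K_S(C)$. The residue lies in the cotangent space $H^0(C,\ad E'\otimes K_C)$ of $\Bun(C)$. It defines a point $z_\phi\in\C^c$, which is the same for all points of $K_n$ and $\widetilde K_n$. By \eqref{unob}, $z_\phi$ determines $\phi$.

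Let $\Phi$ be the vanishing cycle operator of $f$ on constructible functions: the restriction to $f^{-1}(0)$ minus the nearby cycles. It commutes with proper pushforward \cite{Ve}. On a smooth space of dimension $d$, the function $(-1)^d\Phi(1)$ is the Behrend function of $\mathrm{Crit}(f)$, extended by zero \cite{Be}.

The parity of the virtual dimension $\vd=2rc_2-(r-1)c_1^2-(r^2-1)\chi(\cO_S)$ does not depend on $c_2$. Marking $j$ double lines lowers it by $j$. The alternating sum over all markings is the indicator function of $A_n^\circ$. Hence
\begin{equation}\label{ab}
a_n(Z)=(-1)^{\vd}\!\int_{K_n\times z_\phi}\!\Phi(1),\qquad
b_n(Z)=(-1)^{\vd}\!\int_{\widetilde K_n\times z_\phi}\!\Phi\big(1_{A_n^\circ}\big).
\end{equation}

\subsection{Passing between the two compactifications}
Let $A_n^k\subset A_n$ be the locus where $F^{**}/F$ has length $k$. Sending $F$ to $F^{**}$ and the cycle of $F^{**}/F$ is a constructible map. Let
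$$
\Gamma\ \subset\ A_n\times\widetilde A_{n-k}\times\Sym^k(S\setminus C)
$$
be the closure of its graph. Let $p_1$ be the projection to the first factor and $p_2$ the projection to the other two.

\begin{lem}
The maps $p_1$ and $p_2$ are proper, and $p_1^{-1}(K_n)=p_2^{-1}\big(\widetilde K_{n-k}\times\Sym^kZ\big)$ as sets.
\end{lem}

\begin{proof}
It is enough to consider arcs whose generic point lies on the graph. Suppose first that the limit exists in $A_n$, giving a family $F$ on $S_R$. Apply Proposition \ref{limit} to $F^{**}$. This gives a limit in $\widetilde A_{n-k}$ with root $F_0^{**}$. Its bubble points, and the limit of the cycle, lie in the singular set of $F_0$.

Suppose instead that the other two limits exist. Let $F'$ be the reflexive extension to $S_R$ of the root, and put $F=F'\cap F_\eta$. Then $F'/F$ is flat over $R$, so $F_0\subset F_0'$ is torsion-free. It is locally free outside the bubble points and the limit of the cycle.

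So both maps are proper. Moreover, at every point of $\Gamma$ the two sides have the same framed root and the same singular set.
\end{proof}

The indicator function of the graph pushes forward under $p_1$ to $1_{A_n^k}$. Under $p_2$ it pushes forward to $1_{A^\circ_{n-k}}\boxtimes e_k$, where $e_k$ is the Euler characteristic of a product of punctual Quot schemes of $\cO^{\oplus r}$. The function $f$ is pulled back from $U\times\C^c$ on both sides, and it does not depend on the cycle. So
$$
\int_{K_n\times z_\phi}\Phi\big(1_{A_n^k}\big)\ =\ \int_{\widetilde K_{n-k}\times z_\phi}\Phi\big(1_{A^\circ_{n-k}}\big)\cdot\int_{\Sym^kZ}e_k.
$$
The torus-fixed points of the punctual Quot schemes are $r$-tuples of partitions, so $\sum_kq^k\int_{\Sym^kZ}e_k=P^{|Z|}$. Summing over $k$ and using \eqref{ab} gives \eqref{local}. This proves Theorem \ref{compare}. \qed

\section{Calculation on canonically polarised surfaces}

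Let $G$ be adjoint and let $H=K_S$ be ample. Let $E_0$ be the $G$-bundle induced from $K_S$ by the half sum of the positive coroots. The root space of $\alpha$ in $\ad E_0$ is $K_S^{\hgt\alpha}$, where $\hgt\alpha$ is the height. So
$$
c_2(\ad E_0)\ =\ -\frac12K_S^2\sum_\alpha(\hgt\alpha)^2.
$$
The sum of the negative simple root vectors is a Higgs field $\phi_0$ on $E_0$. Let $\gamma_0$ be the type of $E_0$, and write $c_2(\gamma)$ for the second Chern number of the adjoint bundle.

\begin{thm}\label{first}
If $c_2(\gamma)\le c_2(\gamma_0)$ and $\gamma\ne\gamma_0$, then $\VW_{G,\gamma}(S)=0$. Moreover
$$
\VW_{G,\gamma_0}(S)\ =\ \prod_i\left(\frac{1-d_i}{d_i}\right)^{\chi(\cO_S)+\binom{d_i}2K_S^2}.
$$
\end{thm}

\begin{proof}
Let $(E,\phi)$ be a semistable Higgs bundle on $S$. Take the Harder-Narasimhan reduction of $E$ \cite{AAB}. There is a dominant rational cocharacter $\mu$ such that the root $\alpha$ contributes the slope $\alpha(\mu)$ to the Harder-Narasimhan filtration of $\ad E$.

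Let $\alpha_i$ be a simple root with $\alpha_i(\mu)>0$. The induced reduction to the maximal parabolic $P_i$ has positive degree, so $\phi$ does not preserve it. Thus $K_S^{-1}$ maps nontrivially to the bundle associated to $\mathfrak g/\mathfrak p_i$, whose slopes are at most $-\alpha_i(\mu)$. Hence $\alpha_i(\mu)\le K_S^2$.

Apply the Bogomolov inequality and the Hodge index theorem to the Harder-Narasimhan factors of $\ad E$. This gives
$$
-2c_2(\ad E)\ \le\ \sum_\alpha\frac{\alpha(\mu)^2}{K_S^2}\ \le\ K_S^2\sum_\alpha(\hgt\alpha)^2\ =\ -2c_2(\gamma_0).
$$
Bubbles only increase $c_2$. So if $c_2(\gamma)\le c_2(\gamma_0)$, a point of $\cN$ has no bubbles and has $\alpha_i(\mu)=K_S^2$ for all $i$.

The reduction is then to a Borel subgroup, and the root line bundles have degrees $(\hgt\alpha)K_S^2$. So $\phi$ has no components of height $\le-2$. Its components of height $-1$ are nonzero sections of line bundles of degree 0, so they vanish nowhere.

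By Kostant's slice theorem \cite[Theorem 1.2]{Ko}, such a pair is determined up to unique isomorphism by its invariant polynomials. This holds first outside finitely many points, and then on $S$ by Hartogs' theorem. It also shows that $E\cong E_0$. So $\gamma=\gamma_0$, the stabilisers of $\cN$ are trivial, and the only possible fixed point is $(E_0,\phi_0)$.

This point is semistable. Indeed its adjoint Higgs bundle is the direct sum of the chains $K_S^{d_i-1}\oplus\dots\oplus K_S^{1-d_i}$. The proper saturated invariant subsheaves of a chain are its tails, which have negative degree.

Its tangent space is the first hypercohomology of $[\,\cdot\,,\phi_0]\colon\ad E_0\to\ad E_0\otimes K_S$. This map has kernel $\bigoplus K_S^{1-d_i}$ and cokernel $\bigoplus K_S^{d_i}$, and both split off. By Kodaira vanishing the tangent space is therefore $B$, on whose $i$th summand $\C^*$ acts with weight $d_i$. So the fixed locus is a reduced point, with $N^{\vir}=B-B^*\otimes\t$. By Corollary \ref{flags},
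$$
\VW_{G,\gamma_0}(S)\ =\ \frac{e(B^*\otimes\t)}{e(B)}\ =\ \prod_i\left(\frac{1-d_i}{d_i}\right)^{h^0(K_S^{d_i})}.
$$
Riemann-Roch and Kodaira vanishing give the stated exponents.
\end{proof}

\end{document}
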